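\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tail}{tail}
\DeclareMathOperator{\sgn}{sgn}

\title{Kashin's Theorem Without Randomness,\\ up to a Factor $\sqrt{\log\log N}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $\eta>0$, we construct in deterministic polynomial time a subspace of $\R^N$ of dimension at least $(1-\eta)N$ on which the $\ell_1$ and $\ell_2$ norms are proportional up to a factor $O(\sqrt{\log\log N})$. By Kashin's theorem a random subspace achieves a constant factor. The best earlier deterministic bound known to us, due to Guruswami, Lee and Razborov, is $(\log N)^{O(\log\log\log N)}$.

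The proof shows that every vector of the subspace is spread out by exhibiting a single dual certificate that serves all scales at once. The equations of the subspace are chosen by a matrix mirror descent potential, which bounds the norm of this certificate with no logarithmic loss.

A simpler argument gives, for every codimension, explicit subspaces that match the Kashin--Garnaev--Gluskin bound up to a polylogarithmic factor. It yields explicit matrices with $k(\log N)^{O(1)}$ rows for which basis pursuit has the $\ell_2/\ell_1$ recovery guarantee of order $k$.
\end{abstract}

\section{Introduction}

Kashin's theorem~\cite{Kas77} is a cornerstone of high-dimensional convex geometry. It says that $\R^N$ has subspaces of dimension $0.99N$ on which the $\ell_1$ norm is essentially Euclidean. To make this quantitative, define the \emph{distortion} of a subspace $X\subseteq\R^N$ by
\[
\Delta(X)=\max_{x\in X\setminus\{0\}}\frac{\sqrt N\,\norm{x}_2}{\norm{x}_1}\in[1,\sqrt N].
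\]
A random subspace of codimension $m$ has distortion $O\big(\sqrt{(N/m)\log(2N/m)}\big)$, and this is optimal whenever it is below the trivial bound $\sqrt N$~\cite{Kas77,GG84}. Finding such subspaces explicitly is a long-standing problem; see~\cite{Sza06,GLR10}.

\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\underline{The Euclidean Section Problem}

Given $m<N$, find in deterministic time $N^{O(1)}$ a subspace $X\subseteq\R^N$ of codimension at most $m$ whose distortion is comparable to that of a random subspace.
\end{minipage}}
\end{center}

This is a problem of approximate Carath\'eodory type. Up to scaling, the Euclidean norm on $\R^d$ is an average of the seminorms $y\mapsto|\ip{a}{y}|$, and one wants to approximate it by an average of only $O(d)$ of them. As in Maurey's lemma, random sampling succeeds~\cite{FLM77}. Mirrokni, Paes Leme, Vladu and Wong~\cite{MPVW} asked whether the sampling in Maurey's lemma is necessary, and replaced it by mirror descent. Their algorithm works with the coordinates in which the error is measured. Here there is one such coordinate for each point in a net of the sphere, so a direct application takes exponential time.

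Our first contribution removes the randomness from Kashin's theorem at the cost of a factor $\sqrt{\log\log N}$.

\begin{theorem}\label{thm:main}
For every $\eta\in(0,1)$ there is a deterministic algorithm that, given $N\ge4$, runs in time $N^{O(1)}$ and outputs a subspace $X\subseteq\R^N$ with
\[
\dim X\ge(1-\eta)N\qquad\text{and}\qquad\Delta(X)=O_\eta\big(\sqrt{\log\log N}\big).
\]
\end{theorem}

To our knowledge, the best previous bound for subspaces of dimension $\Omega(N)$ was $(\log N)^{O(\log\log\log N)}$~\cite{GLR10}. Our second contribution covers every codimension.

\begin{theorem}\label{thm:width}
There is a deterministic algorithm that, given $N\ge4$ and $1\le m<N$, runs in time $N^{O(1)}$ and outputs a subspace $X\subseteq\R^N$ of codimension at most $m$ with $\Delta(X)\le(\log N)^{O(1)}\sqrt{N/m}$.
\end{theorem}

We do not reach constant distortion. The exponent in the running time of Theorem~\ref{thm:main} is large, and we have not tried to reduce it.

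\subsection{Techniques: flat certificates and mirror descent}

Low distortion means that every $x\in X$ has a noticeable part of its $\ell_2$ norm outside its $\Omega(N)$ largest coordinates. Following~\cite{Ind07,GLR10}, we group the coordinates into overlapping \emph{buckets} and impose linear equations inside each bucket, using $W=O(\log\log N)$ different bucket sizes. In~\cite{GLR10}, each size is used to pass from one scale of sparsity to the next. Every passage loses a factor, and the $W$ losses multiply.

We go from every scale directly to the last one. Given $x\in X$, we build a linear combination $g+h$ of the equations, where $g$ correlates with the large coordinates of $x$ and $h$ has small $\ell_4$ norm. Since $\ip{g+h}{x}=0$, the vector $x$ must correlate with the flat vector $h$, and only the small coordinates of $x$ can supply that correlation.

The two norms of $h$ play different roles. A polylogarithmic loss in $\norm{h}_4$ only affects the number of coordinates on which $x$ is shown to be spread, and exhaustive search in dimension $\sqrt{\log N}$ repairs this at constant cost. A loss in $\norm{h}_2$ goes straight into the distortion. Each coordinate lies in polylogarithmically many buckets, so we need the equations of different buckets to behave like an orthogonal system. We arrange this by choosing them one at a time with a barrier potential, while a second potential enforces the $\ell_4$ bound. The remaining factor $\sqrt W$ arises because each bucket size receives a $1/W$ fraction of the equations.

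\subsection{Applications}

\paragraph{Warm-up: approximating the ball by a zonotope.}
We compute a sum of $(1+\eta)d$ segments that approximates the Euclidean ball of $\R^d$ within a factor $O(\sqrt{\log\log d})$.

\paragraph{Compressed sensing.}
We construct $k(\log N)^{O(1)}$ linear measurements from which $\ell_1$ minimization recovers every vector with the $\ell_2/\ell_1$ guarantee of Cand\`es, Romberg and Tao~\cite{CRT06}.

\paragraph{Few random bits.}
With $N^\gamma$ random bits we obtain dimension $(1-\eta)N$ and distortion $O_\eta(\sqrt{\log(1/\gamma)})$. The bound of Guruswami, Lee and Wigderson~\cite{GLW08} is exponential in $1/\gamma$.

\subsection{Related work}

Fourth moment constructions going back to Rudin~\cite{Rud60} give constant distortion in dimension $\Omega(\sqrt N)$. Indyk~\cite{Ind07} combined extractors with uncertainty principles to get distortion $1+o(1)$ in dimension $N/2^{(\log\log N)^{O(1)}}$. The work closest to ours is~\cite{GLR10}. Constant distortion in proportional dimension is known with $O(N\log N)$ random bits~\cite{AM06}, with $O(N)$ bits~\cite{LS08}, and with $N^\gamma$ bits~\cite{GLW08,IS10}.

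For small codimension, the usual route is the restricted isometry property. Incoherence gives explicit matrices with $m$ rows that have this property for sparsity about $m^{1/2}$~\cite{DeV07}. In restricted ranges of $N$ the exponent was slightly improved by Bourgain et al.~\cite{BDFKK11}, and K\"ummerle and Mixon~\cite{KM26} recently reached $m^{2/3-o(1)}$. Our matrices handle sparsity $m/(\log N)^{O(1)}$, but we prove only the recovery guarantee and not restricted isometry. Expanders give nearly linear sparsity for the $\ell_1/\ell_1$ guarantee~\cite{BGIKS08}.

Several ingredients are borrowed. Hashing at every dyadic scale, followed by noise reduction inside each bucket, is the design of the randomized sketch of Gilbert, Strauss, Tropp and Vershynin~\cite{GSTV07}. Theorem~\ref{thm:width} is a short combination of that idea with known dispersers. The barrier potential is due to Batson, Spielman and Srivastava~\cite{BSS12}, and was interpreted as mirror descent by Allen-Zhu, Liao and Orecchia~\cite{ALO15}. Lemma~\ref{lem:hash} adapts the high min-entropy extractors of~\cite{GW97,RVW00}, and Section~\ref{sec:finish} follows~\cite{GLW08}. The main new steps are Lemma~\ref{lem:select} and Proposition~\ref{prop:tail}.

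\section{Preliminaries}

\subsection{Notation}

Logarithms are in base $2$, and $\norm{A}$ is the operator norm of a matrix. Closeness of distributions refers to total variation distance. For $S\subseteq[N]$ we write $x_S$ for the restriction of $x$ to $S$, and we regard $\R^S$ as a subspace of $\R^N$. Let $x^*_1\ge x^*_2\ge\cdots$ be the sorted absolute values of the coordinates of $x$. For real $k>0$ put
\[
\tail_k(x)=\min_{|S|\le k}\norm{x_{[N]\setminus S}}_2 .
\]
Every coordinate outside the $\lfloor k\rfloor$ largest has absolute value at most $\norm{x}_1/k$, so
\begin{equation}\label{eq:tail}
\tail_k(x)\le\norm{x}_1/\sqrt k .
\end{equation}

\subsection{Pseudorandom objects}

We use the following published results. The objects in the first four can be written down deterministically in time polynomial in their size.

\begin{fact}[Small sample spaces~\cite{AGHP92,ABI86}]\label{fact:bias}
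For $\ell\ge1$ and $0<\mu<1$ there is a multiset in $\{0,1\}^\ell$, whose size is a power of two and is $O(\ell^2/\mu^2)$, on which every nontrivial character has mean at most $\mu$ in absolute value. For every constant $t$ there is a multiset in $\{\pm1\}^\ell$ of size $\ell^{O(1)}$ whose coordinates are $t$-wise independent uniform signs.
\end{fact}

Evaluating characters on the first multiset gives $N$ unit vectors in dimension $O(\mu^{-2}\log^2N)$ whose pairwise inner products are at most $\mu$ in absolute value.

\begin{fact}[Dispersers~\cite{TUZ07}]\label{fact:disp}
There is $L=(\log N)^{O(1)}$ such that for each $K\le N$ there is a bipartite graph with left vertex set $[N]$, left degrees at most $L$, and $M\ge K/L$ right vertices, in which every set of $K$ left vertices has more than $M/2$ neighbors.
\end{fact}

\begin{fact}[Strong extractors~\cite{GUV09}]\label{fact:ext}
For constants $\alpha,\varepsilon>0$ and integers $k\le\ell$ and $\ell'\le(1-\alpha)k$, there are $\ell^{O(1)}$ maps $E_s:\{0,1\}^\ell\to\{0,1\}^{\ell'}$ with the following property. If $s$ is uniform and $i$ is independently uniform on a set of at least $2^k$ points, then $(s,E_s(i))$ is $\varepsilon$-close to uniform.
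\end{fact}

\begin{fact}[Expanders; {\cite{GG81}, \cite[Section 8]{HLW06}}]\label{fact:exp}
For every perfect square $V$ there is an $8$-regular multigraph on $V$ vertices whose nontrivial eigenvalues are at most $5\sqrt2$ in absolute value.
\end{fact}

Call a matrix with $q$ columns \emph{$\delta$-spreading} if every $y$ in its kernel satisfies $\tail_{\delta q}(y)\ge\delta\norm{y}_2$.

\begin{fact}[Kashin's theorem for sign matrices~\cite{Kas77,BDDW08}]\label{fact:kashin}
For each $\eta\in(0,1)$ there is $\delta\in(0,1)$ such that a uniformly random $\lfloor\eta q\rfloor\times q$ sign matrix is $\delta$-spreading with probability tending to $1$ as $q\to\infty$.
\end{fact}

The usual statement is that the kernel has distortion $O_\eta(1)$. The form above follows from $\norm{y}_1\le\sqrt{\delta q}\,\norm{y}_2+\sqrt q\,\tail_{\delta q}(y)$.

\section{A simple bound for every codimension}

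We begin with the simpler construction, which already gives polylogarithmic distortion in proportional dimension.

\begin{proposition}\label{prop:simple}
Given $N\ge4$ and $1\le k\le N$, one can compute in deterministic time $N^{O(1)}$ a matrix $A$ with $k(\log N)^{O(1)}$ rows and $N$ columns of norm at most $1$, such that for all $x\in\R^N$ and $|S|\le k$,
\[
\norm{x_S}_2\le\frac{\norm{x}_1}{4\sqrt k}+(\log N)^{O(1)}\norm{Ax}_2 .
\]
\end{proposition}

\begin{proof}
Take $L$ as in Fact~\ref{fact:disp}, enlarged so that $L\ge16\log(2N)$. For each power of two $K\le k$, take the corresponding disperser and call the neighborhoods of its $M$ right vertices buckets. Its defining property forces $M\le2KL$. Let $a_1,\dots,a_N$ be unit vectors with $|\ip{a_i}{a_j}|\le\mu:=L^{-3}\sqrt{K/k}$ for $i\ne j$. Let $A_Kx$ be the list of the vectors $y_\beta=\sum_{i\in\beta}x_ia_i$ over all buckets $\beta$. Then $A_K$ has $O(M\mu^{-2}\log^2N)=k(\log N)^{O(1)}$ rows.

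For $i\in\beta$, taking the inner product of $y_\beta$ with $a_i$ gives
\[
|x_i|\le\norm{y_\beta}_2+\mu\norm{x_\beta}_1 .
\]
By Markov's inequality, at least half of the buckets satisfy both $\norm{y_\beta}_2^2\le4\norm{A_Kx}_2^2/M$ and $\norm{x_\beta}_1\le4L\norm{x}_1/M$. One of these buckets contains one of the $K$ largest coordinates of $x$. Since $M\ge K/L$, we obtain
\[
\sqrt K\,x^*_K\le2\sqrt L\,\norm{A_Kx}_2+\frac{4\norm{x}_1}{L\sqrt k}.
\]
Stack the matrices $A_K$, of which there are at most $\log(2N)$, and divide by $L$ to get $A$. Its columns have norm at most $1$. Since $\norm{x_S}_2^2\le\sum_KK(x_K^*)^2$, the triangle inequality gives $\norm{x_S}_2\le2L^{3/2}\norm{Ax}_2+\norm{x}_1/(4\sqrt k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
If $m$ is below a suitable power of $\log N$, take $X=\R^N$. Otherwise choose $k\ge m/(\log N)^{O(1)}$ so that $A$ has at most $m$ rows, and take $X=\ker A$. Proposition~\ref{prop:simple} and~\eqref{eq:tail} give $\norm{x}_2\le\frac54\norm{x}_1/\sqrt k$ on $X$.
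\end{proof}

\section{Distortion $O(\sqrt{\log\log N})$}

\paragraph{Overview.}
The subspace is an intersection $X_1\cap X_2$. The first factor ensures that $\tail_{N/R}(x)$ is large, where $R$ is polylogarithmic. To define it we choose the buckets (Section~\ref{sec:buckets}), identify what is needed of the equations in one bucket (Section~\ref{sec:flat}), and select all the equations together (Section~\ref{sec:select}). Section~\ref{sec:cert} contains the certificate. The second factor improves $N/R$ to $\Omega(N)$ (Section~\ref{sec:finish}).

Until the final proof, $\eta\in(0,1/2]$ is a fixed rational number and $N=2^n$, where $n$ is even and sufficiently large in terms of $\eta$. We identify $[N]$ with $\{0,1\}^n$.

\subsection{Buckets}\label{sec:buckets}

\begin{lemma}\label{lem:hash}
There is an absolute constant $c_0\ge1$ such that, for every integer $b$ with $c_0\log n\le b<n$, one can compute in time $N^{O(1)}$ a family of $D\le n^{c_0}$ maps $\pi_s:\{0,1\}^n\to\{0,1\}^{n-b}$ with the following property. If $s$ is uniform and $i$ is independently uniform on a set of at least $2^{n-0.9b}$ points, then $(s,\pi_s(i))$ is $0.01$-close to uniform.
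\end{lemma}

\begin{proof}
We use Fact~\ref{fact:ext} with $\alpha=\varepsilon=10^{-3}$. If $b\ge n/10$ it applies directly, because $(1-\alpha)\lfloor n-0.9b\rfloor\ge n-b$.

Otherwise write $i=(i_1,i_2)$, where $i_2$ consists of the last $10b$ bits. Take extractors $E_s:\{0,1\}^{10b}\to\{0,1\}^{9b}$ with $k=\lfloor9.05b\rfloor$. By Fact~\ref{fact:bias} there is a map $G:\{0,1\}^{9b}\to\{0,1\}^{n-10b}$ such that, for uniform $\zeta$, every nontrivial character of $G(\zeta)$ has mean at most $2^{-b}$ in absolute value. Define
\[
\pi_{s,s'}(i)=\big(i_1',\,E_{s'}(i_2)\big),\qquad i_1'=i_1\oplus G(E_s(i_2)).
\]

Let $i$ be uniform on a set $S$ with $|S|\ge2^{n-0.9b}$. The values of $i_1$ that have fewer than $2^{9.05b}$ completions in $S$ have total probability at most $2^{-0.05b}\le\varepsilon$. Conditioning on $i_1$ therefore shows that
\begin{equation}\label{eq:block}
(s,i_1,E_s(i_2))\ \text{ is $2\varepsilon$-close to }\ (s,i_1,\zeta),
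\end{equation}
where $\zeta$ is independent and uniform. The density of $i_1$ with respect to the uniform measure is at most $2^{0.9b}$, so its $L_2$ norm is at most $2^{0.45b}$. By Parseval's identity, $i_1\oplus G(\zeta)$ is within $2^{-0.55b}\le\varepsilon$ of uniform. Hence $(s,i_1')$ is $3\varepsilon$-close to uniform.

For each fixed $s$, the map $i\mapsto(i_1',i_2)$ is a bijection. Thus $(i_1',i_2)$ is uniform on a set of size $|S|$, and~\eqref{eq:block} applies to it with the seed $s'$. Altogether $(s,s',\pi_{s,s'}(i))$ is $5\varepsilon$-close to uniform.
\end{proof}

Fix a parameter $R$ with $n^{10(c_0+1)}\le R\le N$. Put $b_0=n$, $b_{w+1}=\lceil0.95b_w\rceil$ and $B_w=2^{b_w}$. The indices $w=0,\dots,W-1$ for which $B_w\ge R$ are called \emph{windows}. We have
\begin{equation}\label{eq:W}
W=O\Big(\log\frac{2\log N}{\log R}\Big),\qquad B_{w-1}^{0.85}\le B_w^{0.9},\qquad B_{W-1}^{0.85}\le R^{0.9}.
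\end{equation}

For $w\ge1$, apply Lemma~\ref{lem:hash} with $b=b_w$ to get $D_w$ maps. For $w=0$ use a single constant map, so that $D_0=1$; in this case the conclusion of the lemma holds for every nonempty set. The \emph{buckets} of window $w$ are the sets $\pi_s^{-1}(y)$, indexed by the pairs $(s,y)$. They form $D_w$ partitions of $[N]$, and their number is $M_w=D_wN/B_w$.

A bucket $\beta$ of window $w$ is \emph{regular} if $B_w/2\le|\beta|\le2B_w$. Applying the lemma to the whole cube gives $\sum_\beta\big||\beta|/B_w-1\big|\le0.02M_w$. So at least $0.96M_w$ buckets are regular.

Each bucket of window $w$ will receive at most
\[
r_w=\Big\lfloor\frac{\eta B_w}{WD_w}\Big\rfloor
\]
equations. Since $n$ is large,
\begin{equation}\label{eq:r}
\sum_wM_wr_w\le\eta N,\qquad\frac{B_w}{r_w}\le\frac{2WD_w}{\eta}\le n^{c_0+1}\le R^{0.1},\qquad B_w^{0.9}\le r_w\le\frac{B_w}2 .
\end{equation}

\subsection{Flattening matrices}\label{sec:flat}

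Fix a regular bucket $\beta$, and omit the subscript $w$. For a sign matrix $A_\beta\in\{\pm1\}^{r\times\beta}$ let
\[
H_\beta=\tfrac1rA_\beta^\top A_\beta-I .
\]
This matrix is symmetric and has zero diagonal.

\begin{definition}
The matrix $A_\beta$ is \emph{flattening} if every $z\in\R^\beta$ with at most $B^{1/6}$ nonzero coordinates satisfies
\[
\norm{A_\beta z}_2^2\le2r\norm{z}_2^2\qquad\text{and}\qquad\norm{H_\beta z}_4^4\le\frac{8B}{r^2}\norm{z}_2^4 .
\]
\end{definition}

This property can be certified by one polynomial of constant degree.

\begin{lemma}\label{lem:poly}
There is a nonnegative polynomial $\Psi_\beta$ of degree at most $336$ in the entries of $A_\beta$, with rational coefficients computable in time $B^{O(1)}$, such that:
\begin{enumerate}
\item $\E\Psi_\beta\le1$ when the entries are independent uniform signs;
\item every sign matrix with $\Psi_\beta\le4$ is flattening.
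\end{enumerate}
\end{lemma}

\begin{proof}
Write $H=H_\beta$. For $a,b,c,d\in\beta$ define
\[
T_{abcd}=\frac{r^2}{|\beta|}\sum_{i\in\beta}H_{ia}H_{ib}H_{ic}H_{id},\qquad\omega_{abcd}=I_{ab}I_{cd}+I_{ac}I_{bd}+I_{ad}I_{bc},
\]
and set
\[
\Psi_\beta=4B^{14}\Big(\sum_{a,b}H_{ab}^{42}+\sum_{a,b,c,d}(T_{abcd}-\omega_{abcd})^{42}\Big).
\]
If $\Psi_\beta\le4$, then all entries of $H$ and of $T-\omega$ are at most $B^{-1/3}$ in absolute value. A vector $z$ with at most $B^{1/6}$ nonzero coordinates has $\norm{z}_1^2\le B^{1/6}\norm{z}_2^2$. Hence $\norm{A_\beta z}_2^2=r(\norm{z}_2^2+z^\top Hz)\le2r\norm{z}_2^2$, and
\[
\norm{Hz}_4^4=\frac{|\beta|}{r^2}\sum_{a,b,c,d}T_{abcd}z_az_bz_cz_d\le\frac{2B}{r^2}\big(3\norm{z}_2^4+B^{-1/3}\norm{z}_1^4\big)\le\frac{8B}{r^2}\norm{z}_2^4 .
\]

It remains to bound the mean. Khintchine's inequality gives $\norm{H_{ab}}_{L_{42}}=O(r^{-1/2})$. Fix $a,b,c,d$, not necessarily distinct, and condition on these columns of $A_\beta$. The variable $\xi_i=r^2H_{ia}H_{ib}H_{ic}H_{id}$ vanishes for $i\in\{a,b,c,d\}$. The other $\xi_i$ are conditionally independent. Their conditional $L_{42}$ norms are $O(1)$, by the inequalities of H\"older and Khintchine. With $\rho=I+H$, their common conditional mean is
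\[
\bar\xi=\rho_{ab}\rho_{cd}+\rho_{ac}\rho_{bd}+\rho_{ad}\rho_{bc}-\frac2{r^2}\sum_{t=1}^r(A_\beta)_{ta}(A_\beta)_{tb}(A_\beta)_{tc}(A_\beta)_{td}.
\]
The Marcinkiewicz--Zygmund inequality gives $\norm{T_{abcd}-\bar\xi}_{L_{42}}=O(|\beta|^{-1/2})$. The entries of $\rho$ lie in $[-1,1]$, so $\norm{\bar\xi-\omega_{abcd}}_{L_{42}}=O(r^{-1/2})$. Since $B^{0.9}\le r\le|\beta|$, we conclude that $\E\Psi_\beta=O(B^{18}r^{-21})=O(B^{-0.9})$, which is at most $1$ for large $n$.
\end{proof}

\subsection{Choosing the equations}\label{sec:select}

\begin{lemma}\label{lem:select}
In deterministic time $N^{O(1)}$ one can find, for every window $w$, a set $F_w$ of at least $M_w/2$ regular buckets and a flattening matrix $A_\beta$ for each $\beta\in F_w$, such that
\[
\Big\lVert\sum_w\sum_{\beta\in F_w}\frac1{B_w}A_\beta^\top A_\beta\Big\rVert\le1000 .
\]
\end{lemma}

\begin{proof}
We add rows one at a time. A row $\sigma\in\{\pm1\}^\beta$ in window $w$ has the normalized form $v=\sigma/\sqrt{B_w}$. Let $P$ be the sum of $vv^\top$ over all rows added so far. We maintain a number $u>\norm{P}$, and write
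\[
Y=(uI-P)^{-1},\qquad\Phi=u+\frac{200}N\tr Y .
\]
(The minimum of $\Phi$ over $u$ is the Fenchel dual of a multiple of the mirror map $Z\mapsto-\tr Z^{1/2}$ on density matrices.) Initially $P=0$, $u=10$ and $\Phi=30$.

The \emph{cost} of a row is the value of $v^\top Y^2v$ just before it is added. A regular bucket of window $w$ that has received $t$ rows, of costs $\kappa_1,\dots,\kappa_t$, has the potential
\[
\Lambda_\beta=\E[\Psi_\beta\mid\text{its first $t$ rows}]+\frac{\kappa_1+\dots+\kappa_t+(r_w-t)}{r_w},
\]
where the remaining rows are uniformly random. Initially $\Lambda_\beta\le2$. The bucket is \emph{finished} when $t=r_w$.

As long as some window $w$ has fewer than $M_w/2$ finished buckets, we perform the following three steps, in which $B=B_w$.

\smallskip\noindent\emph{Step 1: move the barrier.}
While $\tr Y^2>N/100$, increase $u$ by $1/N$. We claim that this does not increase $\Phi$. At the end $\norm{Y}\le\sqrt N/10$, so the last increment changed each eigenvalue of $Y$ by a factor of at most $\sqrt2$. Therefore $\tr Y^2\ge N/200$ throughout the motion, and $\partial\Phi/\partial u=1-(200/N)\tr Y^2\le0$.

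\smallskip\noindent\emph{Step 2: choose a bucket.}
Summing over all buckets of the window gives
\[
\sum_\beta\sum_{i\in\beta}(Y^2)_{ii}=D_w\tr Y^2\le M_wB/100 .
\]
At least $M_w/3$ buckets are regular and unfinished. Choose one of them with $\sum_{i\in\beta}(Y^2)_{ii}\le0.03B$.

\smallskip\noindent\emph{Step 3: choose a row.}
Let $\sigma$ range over a $336$-wise independent sample space in $\{\pm1\}^\beta$. Using $|\beta|\le2B$ and the Cauchy--Schwarz inequality,
\[
\E\,v^\top Y^2v\le0.03,\qquad\E\,v^\top Yv=\frac1B\sum_{i\in\beta}Y_{ii}\le\sqrt{0.06}<\frac14,
\]
\[
\operatorname{Var}(v^\top Yv)=\frac2{B^2}\sum_{i,j\in\beta,\ i\ne j}Y_{ij}^2\le\frac{0.06}B .
\]
Call $\sigma$ \emph{admissible} if $v^\top Yv\le1/2$. By Chebyshev's inequality this has probability at least $1-1/B$.

The value of $\Lambda_\beta$ after adding $\sigma$ is nonnegative. Its mean over the sample space is at most the current value, because $\Psi_\beta$ has degree at most $336$ and the mean cost is at most $1$. Hence some admissible $\sigma$ multiplies $\Lambda_\beta$ by at most $(1-1/B)^{-1}$. Find one by enumeration and add it. Admissibility preserves $u>\norm{P}$. By the Sherman--Morrison formula, $\Phi$ increases by
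\[
\frac{200}N\cdot\frac{v^\top Y^2v}{1-v^\top Yv}\le\frac{400}N\,v^\top Y^2v .
\]

\smallskip
We now check the result. The potential $\Lambda_\beta$ changes only when $\beta$ receives a row. As $r_w\le B_w/2$, at all times
\[
\Lambda_\beta\le2(1-1/B_w)^{-r_w}\le4 .
\]
So every finished bucket has $\Psi_\beta\le4$, and its matrix is flattening. Moreover, the rows of any bucket, finished or not, have total cost at most $4r_w$. By~\eqref{eq:r},
\[
\norm{P}<u\le\Phi\le30+\frac{1600}N\sum_wM_wr_w\le830 .
\]
Let $F_w$ consist of the finished buckets. Discarding all other rows only decreases $P$.

The algorithm adds at most $N$ rows and increments $u$ only $O(N)$ times. The number $u$ and the entries of $P$ are bounded multiples of $1/N$. The conditional expectations are obtained by expanding a polynomial of constant degree. So all steps can be done in exact arithmetic in polynomial time.
\end{proof}

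\subsection{The certificate}\label{sec:cert}

Let
\[
X_1=\{x\in\R^N:\ A_\beta x_\beta=0\text{ for all $w$ and all }\beta\in F_w\}.
\]
By~\eqref{eq:r}, its codimension is at most $\eta N$.

\begin{proposition}\label{prop:tail}
Every $x\in X_1$ satisfies $\norm{x}_2\le C\sqrt{W/\eta}\,\tail_{N/R}(x)$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Assume $x\ne0$.

\smallskip\noindent\emph{Scales.}
Order the coordinates by decreasing absolute value. Let $J$ be the largest integer with $2^J\le N/B_{W-1}^{0.85}$. For $0\le j\le J$, let $S_j$ be the set of coordinates with ranks $2^j,\dots,2^{j+1}-1$, and put
\[
a_j=\min_{i\in S_j}|x_i|,\qquad Z^2=\sum_{j=0}^J2^ja_j^2>0 .
\]
We have $\norm{x_{S_0}}_2^2=a_0^2$, and $\norm{x_{S_j}}_2^2\le2^ja_{j-1}^2$ for $j\ge1$. By~\eqref{eq:W}, the sets $S_j$ together contain at least $2^J\ge N/R$ coordinates. Therefore
\begin{equation}\label{eq:head}
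\norm{x}_2\le\sqrt3\,Z+\tail_{N/R}(x).
\end{equation}

Assign $j$ to the first window $w$ for which $2^j\le N/B_w^{0.85}$. By~\eqref{eq:W}, either $w=0$ or $2^j\ge N/B_w^{0.9}$. In both cases the distribution
\[
p_j(\beta)=\frac{|\beta\cap S_j|}{D_w2^j}
\]
on the buckets of window $w$ is $0.01$-close to uniform.

Call $\beta$ \emph{useful} for $j$ if $\beta\in F_w$ and $p_j(\beta)\le2/M_w$. The latter condition says that $|\beta\cap S_j|\le2^{j+1}B_w/N$. The set $F_w$ has $p_j$-measure at least $0.49$. The buckets with $p_j(\beta)>2/M_w$ have $p_j$-measure at most $0.02$. Hence
\begin{equation}\label{eq:useful}
\sum_{\beta\text{ useful for }j}|\beta\cap S_j|\ge\frac{D_w2^j}3 .
\end{equation}

\smallskip\noindent\emph{Definition of the certificate.}
For $\beta\in F_w$ define $z^\beta\in\R^\beta$ as follows. If $i\in\beta\cap S_j$ and $\beta$ is useful for $j$, let $z^\beta_i=a_j\sgn(x_i)$. All other coordinates are zero. Summing over the scales assigned to $w$, we see that $z^\beta$ has at most $4B_w^{0.15}\le B_w^{1/6}$ nonzero coordinates. So the flattening inequalities apply to it. Let $Z_w^2$ be the part of the sum $Z^2$ that comes from these scales. Then
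\begin{equation}\label{eq:z}
\norm{z^\beta}_2^2\le\frac{2B_w}NZ^2,\qquad\sum_{\beta\in F_w}\norm{z^\beta}_2^2\le D_wZ_w^2 .
\end{equation}
Put
\[
g=\sum_w\frac1{D_w}\sum_{\beta\in F_w}z^\beta,\qquad h=\sum_w\frac1{D_w}\sum_{\beta\in F_w}H_\beta z^\beta .
\]
Their sum is
\[
g+h=\sum_w\frac1{D_wr_w}\sum_{\beta\in F_w}A_\beta^\top A_\beta z^\beta ,
\]
which is orthogonal to $x$. By~\eqref{eq:useful} we have $\ip gx\ge Z^2/3$, and so
\begin{equation}\label{eq:corr}
|\ip hx|\ge Z^2/3 .
\end{equation}

\smallskip\noindent\emph{The $\ell_2$ norm.}
Stack the matrices $A_\beta/\sqrt{B_w}$ into one matrix $A$ with $N$ columns. Lemma~\ref{lem:select} says that $\norm{A}^2\le1000$. We have $g+h=A^\top y$, where $y$ has blocks $\frac{\sqrt{B_w}}{D_wr_w}A_\beta z^\beta$. The first flattening inequality, \eqref{eq:z} and~\eqref{eq:r} give
\[
\norm{y}_2^2\le\sum_w\frac{B_w}{D_w^2r_w^2}\cdot2r_w\cdot D_wZ_w^2=\sum_w\frac{2B_w}{D_wr_w}Z_w^2\le\frac{4W}\eta Z^2 .
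\]
Note that the degrees $D_w$ have cancelled. Also $|g_i|\le a_j$ on $S_j$, and $g$ vanishes outside these sets, so $\norm{g}_2\le Z$. Thus
\begin{equation}\label{eq:h2}
\norm{h}_2\le65\sqrt{W/\eta}\;Z .
\end{equation}

\smallskip\noindent\emph{The $\ell_4$ norm.}
Fix one of the $D_w$ partitions of window $w$. It consists of $N/B_w$ disjoint buckets. Summing over those that lie in $F_w$, and using the second flattening inequality and~\eqref{eq:z},
\[
\Big\lVert\sum_\beta H_\beta z^\beta\Big\rVert_4^4\le\frac N{B_w}\cdot\frac{8B_w}{r_w^2}\Big(\frac{2B_wZ^2}N\Big)^2=32\Big(\frac{B_w}{r_w}\Big)^2\frac{Z^4}N .
\]
Now average over the partitions and sum over the windows. The triangle inequality and~\eqref{eq:r} give
\begin{equation}\label{eq:h4}
\norm{h}_4\le3Wn^{(c_0+1)/2}N^{-1/4}Z\le R^{0.1}N^{-1/4}Z .
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Let $T$ be the set of the $\lfloor N/R\rfloor$ largest coordinates of $x$. By H\"older's inequality and~\eqref{eq:h4},
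\[
\norm{h_T}_2\le|T|^{1/4}\norm{h}_4\le R^{-0.15}Z\le Z/12 .
\]
Splitting the inner product in~\eqref{eq:corr} between $T$ and its complement, and using~\eqref{eq:h2}, we get
\[
\frac{Z^2}3\le\frac Z{12}\norm{x}_2+65\sqrt{W/\eta}\;Z\tail_{N/R}(x).
\]
So $Z\le\norm{x}_2/4+195\sqrt{W/\eta}\,\tail_{N/R}(x)$. Substituting this in~\eqref{eq:head} completes the proof, since $\sqrt3/4<1/2$.
\end{proof}

\subsection{From $N/R$ coordinates to a constant fraction}\label{sec:finish}

\begin{lemma}\label{lem:tanner}
Let $q\le N$ be a power of $64$ that is sufficiently large in terms of $\delta$. Given a $\delta$-spreading sign matrix with $q$ columns and at most $\eta q$ rows, one can compute in time $N^{O(1)}$ a subspace $X_2\subseteq\R^N$ of codimension at most $2\eta N$ on which
\[
\tail_{N/R}(x)\le(\sqrt2/\delta)^t\,\tail_{\delta^2N/4}(x),\qquad t=1+\Big\lceil\frac{20\log R}{\log q}\Big\rceil .
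\]
\end{lemma}

\begin{proof}
Write $q=64^j$. The number $V=N/q$ is a perfect square. The $2j$-th power of the graph in Fact~\ref{fact:exp} is $q$-regular. Its nontrivial normalized eigenvalues are at most $\lambda=(50/64)^j\le q^{-1/20}$ in absolute value. Its bipartite double cover has $2V$ vertices and $N$ edges, and we identify the edges with $[N]$. Let $E(v)$ be the set of edges at the vertex $v$. Define $X_2$ by requiring, for every $v$, that $x_{E(v)}$ lie in the kernel of the given matrix. This imposes at most $2\eta N$ equations.

Let $T_0$ be any set of at most $\delta^2N/4$ edges. Given $T_i$, let $Q_{i+1}$ be the set of vertices that meet more than $\delta q$ edges of $T_i$. Let $T_{i+1}$ be the set of edges with both ends in $Q_{i+1}$. For $x\in X_2$,
\begin{equation}\label{eq:peel}
\norm{x_{[N]\setminus T_{i+1}}}_2^2\le\sum_{v\notin Q_{i+1}}\norm{x_{E(v)}}_2^2\le\delta^{-2}\sum_{v\notin Q_{i+1}}\norm{x_{E(v)\setminus T_i}}_2^2\le2\delta^{-2}\norm{x_{[N]\setminus T_i}}_2^2 .
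\end{equation}

We have $|Q_1|\le2|T_0|/(\delta q)\le\delta V/2$. Suppose that $i\ge1$ and $|Q_i|\le\delta V/2$. Every vertex of $Q_{i+1}$ sends more than a $\delta$ fraction of its edges into $Q_i$, while $Q_i$ has density at most $\delta/2$ on each side. Applying the eigenvalue bound to the centered indicator of $Q_i$ on each side gives
\[
|Q_{i+1}|\le(2\lambda/\delta)^2|Q_i|\le q^{-1/20}|Q_i| .
\]
Therefore $|T_t|\le q|Q_t|\le Nq^{-(t-1)/20}\le N/R$. Iterating~\eqref{eq:peel} proves the lemma.
\end{proof}

We can now assemble the construction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $N=2^n$ with $n$ even and large. Take $R=n^{10(c_0+1)}$, so that $W=O(\log\log N)$. Let $q$ be the largest power of $64$ not exceeding $\sqrt n$, and fix a rational $\delta$ as in Fact~\ref{fact:kashin}.

There are at most $2^{q^2}\le N$ sign matrices of size $\lfloor\eta q\rfloor\times q$. To test whether one is $\delta$-spreading, it suffices to check that at most $2^q$ rational quadratic forms are positive semidefinite on its kernel. So we can find a $\delta$-spreading matrix in polynomial time. In Lemma~\ref{lem:tanner} we then have $t=O(1)$.

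The subspace $X_1\cap X_2$ has codimension at most $3\eta N$. By Proposition~\ref{prop:tail}, Lemma~\ref{lem:tanner} and~\eqref{eq:tail}, its vectors satisfy
\begin{equation}\label{eq:final}
\norm{x}_2\le C\sqrt{W/\eta}\,(\sqrt2/\delta)^t\cdot\frac{2\norm{x}_1}{\delta\sqrt N}=O_\eta(\sqrt W)\,\frac{\norm{x}_1}{\sqrt N}.
\end{equation}

For a general large $N$, let $N_0$ be the power of $4$ in $(\eta N/4,\eta N]$. Use the construction on $\lfloor N/N_0\rfloor$ disjoint blocks of $N_0$ coordinates, and set the remaining coordinates to zero. The codimension is at most $4\eta N$. Summing~\eqref{eq:final} over the blocks shows that the distortion grows by a factor of at most $\sqrt{N/N_0}\le2/\sqrt\eta$. To finish, run the construction with a rational parameter at most $\eta/4$ in place of $\eta$. For the boundedly many small values of $N$, output $\R^N$.
\end{proof}

\section{Applications}

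\subsection{Warm-up: approximating the ball by a zonotope}

We return to the formulation in terms of sparse averages.

\begin{corollary}
For every $\eta>0$ there is a deterministic polynomial time algorithm that, given $d\ge4$, finds $N=\lceil(1+\eta)d\rceil$ vectors $a_i\in\R^d$ such that
\[
\frac{\norm{y}_2}{O_\eta(\sqrt{\log\log d})}\le\sum_{i=1}^N|\ip{a_i}y|\le\norm{y}_2\qquad\text{for all }y\in\R^d .
\]
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} provides a subspace of $\R^N$ of dimension at least $d$ and distortion $O_\eta(\sqrt{\log\log d})$. Take $d$ orthonormal vectors in it as the columns of a matrix $U$, and let the $a_i$ be the rows of $U/(2\sqrt N)$. The sum in the statement equals $\norm{Uy}_1/(2\sqrt N)$, which gives both bounds. The factor $2$ leaves room to round the entries to $O(\log N)$ bits.
\end{proof}

The sum is the support function of the zonotope $\sum_i[-a_i,a_i]$. This zonotope therefore lies between two Euclidean balls whose radii differ by a factor $O_\eta(\sqrt{\log\log d})$.

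\subsection{Compressed sensing}

Let $\sigma_k(x)=\min_{|S|\le k}\norm{x_{[N]\setminus S}}_1$.

\begin{corollary}
Let $A$ be the matrix of Proposition~\ref{prop:simple}, which has $k(\log N)^{O(1)}$ rows. Let $y=Ax+e$ with $\norm{e}_2\le\nu$. Every minimizer $\hat x$ of $\norm{z}_1$ subject to $\norm{Az-y}_2\le\nu$ satisfies
\[
\norm{\hat x-x}_2\le\frac{5\,\sigma_k(x)}{\sqrt k}+(\log N)^{O(1)}\nu .
\]
\end{corollary}

\begin{proof}
Put $v=\hat x-x$, so that $\norm{Av}_2\le2\nu$. By Proposition~\ref{prop:simple}, every set $S$ of size $k$ satisfies
\begin{equation}\label{eq:nsp}
\norm{v_S}_2\le\frac{\norm{v}_1}{4\sqrt k}+\tau,\qquad\text{where }\tau=(\log N)^{O(1)}\nu .
\end{equation}
First let $S$ hold the $k$ largest coordinates of $x$. The inequality $\norm{\hat x}_1\le\norm{x}_1$ gives
\[
\norm{v}_1\le2\norm{v_S}_1+2\sigma_k(x)\le\tfrac12\norm{v}_1+2\sqrt k\,\tau+2\sigma_k(x).
\]
So $\norm{v}_1\le4\sqrt k\,\tau+4\sigma_k(x)$. Next let $S$ hold the $k$ largest coordinates of $v$. Then~\eqref{eq:nsp} and~\eqref{eq:tail} give $\norm{v}_2\le\frac54\norm{v}_1/\sqrt k+\tau\le5\sigma_k(x)/\sqrt k+6\tau$.
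\end{proof}

In particular, $\varepsilon^{-2}(\log N)^{O(1)}$ explicit linear measurements determine every point of the simplex to within $\varepsilon$ in $\ell_2$. Projecting the estimate onto the simplex and running the algorithm of~\cite{MPVW} solves the approximate Carath\'eodory problem for the simplex from these measurements alone, with error $O(\varepsilon)$ and $O(1/\varepsilon^2)$ vertices.

\subsection{Few random bits}

A larger matrix in Lemma~\ref{lem:tanner} permits a larger $R$, and hence fewer windows.

\begin{corollary}
Fix $\eta\in(0,1)$ and $\gamma\in(0,1/2]$. There is a polynomial time algorithm that uses at most $N^\gamma$ random bits and outputs a subspace of $\R^N$ of dimension at least $(1-\eta)N$. With probability tending to $1$ as $N\to\infty$, its distortion is $O_\eta(\sqrt{\log(1/\gamma)})$.
\end{corollary}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, we may assume that $N$ is a large power of $4$, using the same subspace on every block. Take $R=N^{\gamma/2}$, and let $q$ be the largest power of $64$ not exceeding $R$. Draw the sign matrix of Lemma~\ref{lem:tanner} at random. This takes at most $q^2\le N^\gamma$ bits, and by Fact~\ref{fact:kashin} the matrix is $\delta$-spreading with probability tending to $1$. Now $t=O(1)$, and $W=O(\log(1/\gamma))$ by~\eqref{eq:W}. The claim follows from~\eqref{eq:final}.
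\end{proof}

\end{document}
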